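\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\thepart}{\Roman{part}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\form}{\mathfrak{a}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title[The dimension of elliptic measure]{The dimension of elliptic measure for operators with bounded measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
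We prove that the elliptic measure of any uniformly elliptic divergence form operator, in any domain of $\RR^n$, $n\ge3$, is carried by a set of Hausdorff dimension at most $n-e^{-C\sqrt\Lambda}$. Here $\Lambda$ is the ellipticity ratio and $C$ is an absolute constant. The coefficients need not be symmetric or have any regularity. This is the content of Part~\ref{part:free}, which rests on an entropy estimate for the conditioned diffusion.

In Part~\ref{part:sharp} we fix the dimension and determine the smallest possible gap up to a logarithm. It lies between $c_n\Lambda^{-(n-1)/2}$ and $C_n(\log\Lambda)^{n-1}\Lambda^{-(n-1)/2}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Previous Results}

Let $L=-\divg(A\nabla)$ be uniformly elliptic in a domain $\Omega\subset\RR^n$. Its elliptic measure $\omega_L$ records which part of the boundary is reached by the associated diffusion. For coefficients satisfying the Carleson condition of Dahlberg, Kenig and Pipher, this measure reflects the geometry faithfully. Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ}, completing \cite{KP}, showed that in a uniform domain with Ahlfors regular boundary, $\omega_L$ is an $A_\infty$ weight exactly when the boundary is uniformly rectifiable.

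For general bounded measurable coefficients both implications fail \cite{CFK,MM,DM}. Even the number $n-1$ loses its role: Sweezy \cite{Sw} constructed planar elliptic measures of dimension arbitrarily close to $2$. This leaves a basic question, which makes sense for every operator and every domain: \emph{how large a set can the diffusion see?} We write $\dim\omega$ for the least Hausdorff dimension of a Borel set of full $\omega$-measure. For the Laplacian the following is known.

\begin{theorem}\label{thm:known}
Let $\omega$ be the harmonic measure of a domain in $\RR^n$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $n=2$, then $\dim\omega\le1$ \cite{JW}. If $n=3$, then $\dim\omega$ may exceed $2$ \cite{W}.
\item There is $b_n>0$ such that $\dim\omega\le n-b_n$ \cite{Bo}.
\item The constant $b_n$ can be taken independent of $n$. One has $\dim\omega\le n-2/3$ \cite{X1}, and indeed $\dim\omega<n-1+e^{-2}$ \cite{X2}.
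\end{enumerate}
\end{theorem}

Part (c) is very recent, and settles a conjecture of Bishop \cite{Bi}. The explicit bounds obtained from Bourgain's method \cite{BG,ABG} are far smaller, and the one in \cite{BG} is of order $n^{-2n(n-1)}/\log n$. Hausdorff dimension cannot be replaced by packing dimension in these statements \cite{GM}.

Bourgain's argument also applies to measurable coefficients. It then passes through the Harnack inequality, whose constant degenerates both with the dimension and with the ellipticity. Two problems arise. Is (c) a feature of the Laplacian, or does it hold, like Wiener's criterion, for all uniformly elliptic operators? And how does the gap depend on the ellipticity? In the plane, solutions are quasiconformal images of harmonic functions, so \cite{JW} and Astala's theorem \cite{As} lead to a gap of order at least $\Lambda^{-1/2}$, a route followed in work of Guill\'en-Mola. No such change of variables is available when $n\ge3$.

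\subsection{Main Results and Proof Techniques}

Throughout, $n\ge3$ and $A$ is a real measurable matrix such that, almost everywhere,
\begin{equation}\label{ell}
|\xi|^2\le A\xi\cdot\xi,\qquad |A\xi|^2\le\Lambda\,A\xi\cdot\xi,\qquad \xi\in\RR^n .
\end{equation}
For symmetric $A$ this says that $I\le A\le\Lambda I$. Every uniformly elliptic matrix has a multiple satisfying \eqref{ell}, and \eqref{ell} is invariant under transposition. Set
\[
b(n,\Lambda):=n-\sup\dim\omega_L,
\]
where the supremum runs over all domains in $\RR^n$ and all $A$ as in \eqref{ell}. Our first result answers the first problem.

\begin{theorem}\label{thm:free}
There is an absolute constant $C$ such that, for every $n\ge3$, every domain $\Omega\subset\RR^n$ and every $A$ satisfying \eqref{ell},
\[
\dim\omega_L\le n-e^{-C\sqrt\Lambda}.
\]
\end{theorem}

The second result answers the second problem, up to a logarithm.

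\begin{theorem}\label{thm:sharp}
For every $n\ge3$ there are $c_n,C_n>0$ such that, for $\Lambda\ge2$,
\[
c_n\,\Lambda^{-\frac{n-1}2}\le b(n,\Lambda)\le C_n(\log\Lambda)^{n-1}\Lambda^{-\frac{n-1}2}.
\]
The upper bound is given by symmetric matrices in bounded domains.
\end{theorem}

\begin{remark}
\begin{enumerate}[label=\textup{(\roman*)}]
\item By Theorem \ref{thm:sharp}, no power of $\Lambda$ can replace the exponential in Theorem \ref{thm:free}.
\item We do not know whether $\sqrt\Lambda$ is optimal in Theorem \ref{thm:free}, or whether the logarithm is needed in Theorem \ref{thm:sharp}.
\item For the Laplacian our numerical constant is much worse than those of \cite{X1,X2}.
\end{enumerate}
\end{remark}

Both lower bounds start from Proposition \ref{prop:thin}: if $\omega_L$ has almost full dimension, then the Green function is large only on a thin set. We then show that the flux cannot reach the boundary through so thin a set.

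In Part \ref{part:free} we follow the diffusion backwards from its exit point. At time $t$ its law has Fisher information $O(1/t)$, and lies within transport distance $O(\sqrt{\Lambda t})$ of $\omega_L$. A Gaussian inequality, in the spirit of the HWI inequality of Otto and Villani \cite{OV}, then prevents it from concentrating. The coefficients are never differentiated, and the De Giorgi--Nash--Moser theory is used only qualitatively.

In Part \ref{part:sharp} we use Carleman's method on spheres, as Bella and Sch\"affner did for local boundedness \cite{BS}, together with a Carleson packing argument related to mean porosity \cite{KR}. The examples are trees of thin insulated wires. As in \cite{DM}, we prescribe a solution and read off the coefficients. The trees are then iterated in the manner of \cite{W}.

\section{Preliminaries}

\subsection{Definitions}

If $\Omega$ is unbounded, $\omega_L^X$ is the increasing limit of the restrictions to $\partial\Omega$ of the elliptic measures of $\Omega\cap B(0,r)$. We may therefore assume that $\Omega$ is bounded. Put $A=I$ outside $\Omega$ and $\form(v,w)=\int A\nabla v\cdot\nabla w$. We use the classical theory \cite{St,GW}: the maximum principle, the Caccioppoli and Harnack inequalities, the bound $G(x,y)\lesssim|x-y|^{2-n}$ for Green functions, and the fact that the irregular boundary points form an $\omega_L$-null set.

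Fix $0\le f\in C_c^\infty(\Omega)$, $f\not\equiv0$. Let $u\in W^{1,2}_0(\Omega)$ solve $-\divg(A^T\nabla u)=f$, and extend it by zero. It is bounded and non-negative. The measure $\omega=\int\omega_L^Xf(X)\,dX$ has the same null sets as each $\omega_L^X$, and
\begin{equation}\label{riesz}
\form(\phi,u)=\int f\phi-\int\phi\,d\omega
\end{equation}
for bounded quasi-continuous $\phi\in W^{1,2}_{\rm loc}(\RR^n)$. With $F=A^T\nabla u$ and $\en=F\cdot\nabla u$, we have $|\nabla u|^2\le\en$ and $|F|^2\le\Lambda\en$.

\emph{Until the end of Section \ref{sec:pack} we assume that $\dim\omega>n-b$ for some $b\in(0,1]$, and we bound $b$ from below.} The set where $\limsup_{r\to0}r^{b-n}\omega(B(x,r))>1$ has dimension at most $n-b$. Hence there is a compact set $E$ of regular boundary points with $\omega(E)>0$ and
\begin{equation}\label{frost}
\omega(B(x,r))\le C_*r^{n-b},\qquad x\in E,\ r>0 .
\end{equation}
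Multiplying $f$ by a constant, we arrange that $\mu:=\omega|_E$ is a probability measure.

Constants $C_*$ may depend on all the data, but not on the scale. Constants $c,C$ are absolute in this section and in Part \ref{part:free}, and depend on $n$ in Part \ref{part:sharp}.

\subsection{Properties of solutions and elliptic measures}

\begin{lemma}\label{lem:growth}
We have $u\le C_*\dist(\cdot,E)^{2-b}$.
\end{lemma}

\begin{proof}
Let $x\in E$ and let $r$ be small. In $B(x,2r)$ we have $u+v=h$, where $v$ is the Green potential of $\omega$ in that ball and $h\ge0$ is an adjoint solution. Since $x$ is regular, the averages of $u$ over $B(x,\delta)$ tend to $0$ with $\delta$. Those of $v$ are at most $C_*\int_{B(x,2r)}|x-y|^{2-n}d\omega(y)\le C_*r^{2-b}$. Thus $h(x)\le C_*r^{2-b}$, and Harnack's inequality gives $u\le h\le C_*r^{2-b}$ in $B(x,r)$.
\end{proof}

Let $P_t=e^{t\Delta}$ be the Euclidean heat semigroup, and let $\mu_t=P_t\mu$. For $\kappa>0$ set
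\[
\Theta_\kappa(t)=\int\frac{u}{u+\kappa t\mu_t}\,\mu_t\,dx .
\]

\begin{prop}\label{prop:thin}
For every $\kappa>0$,
\[
\limsup_{t_0\to0}\frac1{\log(1/t_0)}\int_{t_0}^1\Theta_\kappa(t)\frac{dt}t\le\sqrt{2b/\kappa}+2\sqrt\Lambda\,b .
\]
\end{prop}

\begin{proof}
Write $T=\log(1/t_0)$ and $I(t)=\int|\nabla\mu_t|^2/\mu_t$. By \eqref{frost}, $\mu_t\le C_*t^{-b/2}$ for $t\le1$. Since $I=-\frac d{dt}\int\mu_t\log\mu_t$, it follows that
\begin{equation}\label{fisher}
\int_{t_0}^1I\,dt\le\tfrac b2T+C_* .
\end{equation}
Fix a smooth $0\le\zeta\le1$, equal to $1$ near $E$, with $\int\zeta^2d\omega\le2$. Put
\[
s=\kappa t\mu_t,\qquad\theta=\frac u{u+s},\qquad y=\log\Big(1+\frac us\Big),\qquad g(t)=\int\zeta^2\mu_ty,\qquad\mathcal E(t)=\int\frac{\zeta^2\mu_t\,\en}{(u+s)^2}.
\]
We have $\partial_t(\mu_ty)=(y-\theta)\Delta\mu_t-\theta\mu_t/t$ and
\[
\nabla(y-\theta)=\theta\nabla y=\frac{\theta\nabla u}{u+s}-\theta^2\frac{\nabla\mu_t}{\mu_t}.
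\]
Where $\zeta\ne1$, both $\mu_t$ and $\nabla\mu_t$ are exponentially small in $1/t$, while $y\le C_*/t$. Integrating by parts, we obtain
\begin{equation}\label{theta}
\Theta_\kappa(t)/t\le-g'(t)+I+\sqrt{I\mathcal E}+C_* .
\end{equation}

Next apply \eqref{riesz} to $\phi=\zeta^2\mu_t/(u+s)\le\zeta^2/(\kappa t)$. The gradient of $\mu_t/(u+s)$ is $(u\nabla\mu_t-\mu_t\nabla u)/(u+s)^2$. Hence
\[
\mathcal E\le\frac2{\kappa t}+\sqrt{\Lambda\mathcal E}\,\big(\sqrt I+C_*\big),\qquad\text{so that}\qquad\mathcal E\le\frac4{\kappa t}+2\Lambda I+C_* .
\]
Finally, $g\ge0$. Lemma \ref{lem:growth} gives $\int u\mu_t\le C_*t^{1-b/2}$, so by Jensen's inequality
\[
g(t_0)\le\int\mu_{t_0}\log\Big(1+\frac u{t_0}\Big)+\int_\Omega\mu_{t_0}\log\Big(1+\frac1{\kappa\mu_{t_0}}\Big)\le\tfrac b2T+C_* .
\]
Integrate \eqref{theta} and use \eqref{fisher}. The upper limit in the statement is at most $b+\big(\frac b2(\frac4\kappa+\Lambda b)\big)^{1/2}$.
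\end{proof}

\part{A gap independent of the dimension}\label{part:free}

We shall bound $\Theta_\kappa$ from below. Section \ref{sec:gauss} shows that a smooth density lying near $\mu$ must overlap with $\mu_t$. Section \ref{sec:diff} constructs such densities underneath the Green function.

\section{A Gaussian inequality}\label{sec:gauss}

\begin{lemma}\label{lem:gauss}
Let $K\ge1$ and $\tau>0$. Let $\nu\ge0$ be bounded and compactly supported, with $\sqrt\nu\in W^{1,2}(\RR^n)$. Assume that $\tau\int|\nabla\nu|^2/\nu\le K^2$ and that
\begin{equation}\label{near}
\Big|\int\phi\,\nu-\int\phi\,d\mu\Big|\le\tfrac1{100}\|\phi\|_\infty+K\sqrt\tau\,\Lip(\phi)
\end{equation}
for all bounded Lipschitz $\phi$. Then $B=\{\nu>\mu_{2\tau}/2\}$ satisfies $\int_B\mu_{2\tau}\ge\frac25e^{-10^4K^2}$.
\end{lemma}

\begin{proof}
Taking $\phi=1$ gives $|\int\nu-1|\le0.01$, and so $\int_B\nu\ge0.49$. Let $q=P_\tau1_B$ and $\psi=\sqrt{\log(1/q)}$.

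Let $Z$ be a standard Gaussian vector, conditioned on $x+\sqrt{2\tau}Z\in B$. For unit $v$ and $\lambda>0$, Jensen's inequality gives $\exp(\lambda\,\mathbb EZ\cdot v)\le e^{\lambda^2/2}/q(x)$. Hence $|\mathbb EZ|\le\sqrt2\,\psi(x)$. Since $\nabla\log q(x)=\mathbb EZ/\sqrt{2\tau}$, we get $\Lip(\psi)\le1/(2\sqrt\tau)$.

The Gaussian logarithmic Sobolev inequality \cite{BGL} states that
\[
P_\tau(\nu\log\nu)-P_\tau\nu\,\log P_\tau\nu\le\tau P_\tau(|\nabla\nu|^2/\nu).
\]
For any bounded $\varphi$, the left side is at least $P_\tau(\nu\varphi)-P_\tau\nu\log P_\tau e^\varphi$. At the point $x$ take $\varphi=\psi(x)^21_B$, for which $P_\tau e^\varphi(x)\le2$. Integration in $x$ gives
\[
\int\psi^2P_\tau(\nu1_B)\le K^2+1.01\log2\le2K^2 .
\]
Let $\phi_0=(1-\psi/(100K))^+$. By the Cauchy--Schwarz inequality, $\int\phi_0P_\tau\nu\ge0.49-0.015$. Applying \eqref{near} to $P_\tau\phi_0$, we find that $\int\phi_0\mu_\tau\ge\frac25$. To conclude, note that $q\ge e^{-10^4K^2}\phi_0$ and $\int_B\mu_{2\tau}=\int q\mu_\tau$.
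\end{proof}

\section{Proof of Theorem \ref{thm:free}}\label{sec:diff}

\subsection{The conditioned diffusion}

Fix a compactly supported Lipschitz function $\chi$ with $1_E\le\chi\le1$ and $\int\chi\,d\omega\le1.001$. Let $J$ be a large integer and set $w_{J+1}=0$. For $j=J,\dots,0$ define $w_j\in\chi+W_0^{1,2}(\Omega)$ by
\[
\form(w_j,\varphi)+\int h_j\varphi=0\quad\text{for }\varphi\in W^{1,2}_0(\Omega),\qquad h_j:=2^j(w_j-w_{j+1})1_\Omega .
\]
Put $\nu_j=uh_j$. This is a discrete version of the law of the diffusion at time $2^{-j}$ before it exits. Below, $C_*$ is independent of $j$ and $J$.

For $j<J$ we have $h_j\in W^{1,2}_0(\Omega)$ and $\form(h_j,\varphi)=2^j\int(h_{j+1}-h_j)\varphi$. The maximum principle and induction give $0\le w_j\le1$ and $h_j\ge0$. In particular,
\begin{equation}\label{under}
0\le h_j\le2^j,\qquad u\ge2^{-j}\nu_j .
\end{equation}
Each $w_j$ is a bounded subsolution. By Caccioppoli's inequality, $\int\varphi h_j$ is therefore bounded for each fixed $\varphi\in C_c^\infty(\Omega)$. Thus $\int fh_j\le C_*$, and $w_J\to0$ in measure on $\Omega$ as $J\to\infty$. By \eqref{riesz},
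\[
\int\nu_j=\int\chi\,d\omega-\int fw_j\le1.001,\qquad\int\nu_j\le\int\nu_{j+1}.
\]
Let $j<J$ and let $\phi\in W^{1,2}(\Omega)$ be bounded. Testing the equation of $h_j$ with $u\phi$, and that of $u$ with $h_j\phi$, we get
\begin{equation}\label{flow}
2^j\int\phi\,(\nu_j-\nu_{j+1})=-\int uA\nabla h_j\cdot\nabla\phi+\int h_jA\nabla\phi\cdot\nabla u-\int fh_j\phi .
\end{equation}
Define
\[
a_j=2^{-j}\int\Big(\frac u{h_j}A\nabla h_j\cdot\nabla h_j+\frac{h_j}u\,\en\Big)\quad(j<J),\qquad a_j=0\quad(j\ge J).
\]

\begin{lemma}\label{lem:entropy}
For every $k$ we have $\sum_{j<k}a_j\le2k+C_*$.
\end{lemma}

\begin{proof}
Let $H_j=\int\nu_j\log(h_j/u)$. Take $\phi=\log\frac{h_j+\delta}{u+\delta}$ in \eqref{flow}, and let $\delta\to0$. On the right side, the mixed terms tend to $2\form(h_j,u)=2\int fh_j$, and $-h_j\phi\le u+\delta$. So the upper limit of the right side is at most $-2^ja_j+C_*$.

On the left side, $\int\phi\nu_j\to H_j$. The inequality $\log x\le x-1$ gives
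\[
\int\phi\,\nu_{j+1}\le H_{j+1}+\int u(h_j+\delta-h_{j+1})\le H_{j+1}+\delta\int u .
\]
Hence $a_j\le H_{j+1}-H_j+C_*2^{-j}$. Finally $H_0\ge-\int u^2$, while \eqref{under} gives
\[
H_k=\int\nu_k\log(h_k^2/\nu_k)\le1.001\cdot2k\log2+|\Omega| .\qedhere
\]
\end{proof}

\subsection{Distance to the elliptic measure}

Let $\phi$ be bounded and Lipschitz. By \eqref{flow}, \eqref{ell} and the Cauchy--Schwarz inequality,
\begin{equation}\label{step}
\Big|\int\phi\,(\nu_j-\nu_{j+1})\Big|\le2\sqrt{\Lambda2^{-j}a_j}\,\Lip(\phi)+C_*2^{-j}\|\phi\|_\infty,\qquad j<J .
\end{equation}
For $j=J$, the same computation and \eqref{riesz} give
\[
\int\phi\,\nu_J-\int\phi\chi\,d\omega=-\int uA\nabla w_J\cdot\nabla\phi+\int w_JA\nabla\phi\cdot\nabla u-\int fw_J\phi .
\]
Testing the equation of $w_J$ with $u^2w_J$ shows that $\|u\nabla w_J\|_2\le C_*\|w_J\nabla u\|_2$, and this tends to $0$ as $J\to\infty$. Given $k$, we may thus fix $J>k$ so that the last display is at most $2^{-k}(\Lip(\phi)+\|\phi\|_\infty)$ in absolute value, for all $\phi$.

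\subsection{End of the proof}

Let $\bar a_j=\sum_{i\ge0}2^{-i/2}a_{j+i}$. Lemma \ref{lem:entropy} gives $\sum_{j<k}\bar a_j\le7k+C_*$. So if $k$ is large, there are at least $k/2$ indices $j$ with $\sqrt k\le j<k$ and $\bar a_j\le20$. For such $j$ we have $\int|\nabla\nu_j|^2/\nu_j\le2^{j+1}a_j\le40\cdot2^j$. Summing \eqref{step}, we also have
\[
\Big|\int\phi\,\nu_j-\int\phi\,d\mu\Big|\le\tfrac1{100}\|\phi\|_\infty+C\sqrt{\Lambda2^{-j}}\,\Lip(\phi).
\]
Hence Lemma \ref{lem:gauss} applies with $K^2=C\sqrt\Lambda$ whenever $t=2\tau$ lies in $[2^{1-j}\sqrt\Lambda,\,2^{2-j}\sqrt\Lambda]$. Put $\kappa=1/(8\sqrt\Lambda)$. On the set $B$ of that lemma, \eqref{under} gives $u\ge\kappa t\mu_t$. Therefore $\Theta_\kappa(t)\ge\frac15e^{-C\sqrt\Lambda}$ for these $t$.

These intervals fill at least half of $[2^{-k},1]$ in logarithmic measure. Proposition \ref{prop:thin} now yields
\[
\tfrac1{10}e^{-C\sqrt\Lambda}\le4\Lambda^{1/4}\sqrt b+2\sqrt\Lambda\,b .
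\]
Thus $b\ge e^{-C\sqrt\Lambda}$, with a larger absolute constant $C$. \qed

\part{The sharp power of the ellipticity}\label{part:sharp}

Sections \ref{sec:local} and \ref{sec:pack} prove the lower bound in Theorem \ref{thm:sharp}, and Section \ref{sec:opt} proves the upper bound. Set
\[
\eps=\Lambda^{-\frac{n-1}2},\qquad\kappa=\Lambda^{\frac{n-3}2},\qquad\text{so that}\quad\Lambda\kappa\eps=1 .
\]

\section{The volume needed to carry the flux}\label{sec:local}

\begin{lemma}\label{lem:local}
For every $C_0$ there is $\eta=\eta(n,C_0)>0$ with the following property. Let $B$ be a ball of radius $r$ with $4B\cap\spt f=\emptyset$, let $m>0$, and let $s=\kappa mr^{2-n}$. Assume that
\[
m\le\omega(B)\le\omega(4B)\le C_0m,\qquad\int_{3B}\en\le C_0\int_{2B}\en,\qquad|4B\cap\{u>s\}|\le\tfrac1{16}|B| .
\]
Then $W:=\int_{4B\cap\{u<2s\}}\sqrt{u/s}\ \ge\eta\eps r^n$.
\end{lemma}

\begin{proof}
By scaling we may take $r=m=1$, so that $s=\kappa$. Suppose that $W<\eta\eps$, with $\eta$ small. Constants here may depend on $C_0$.

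\noindent\textbf{Step 1.} The low levels carry little flux.

Let $\phi$ be a cutoff between $3B$ and $4B$, and let $X=\int_{\{u<2s\}}\phi^2\en\,u^{-1/2}$. Test \eqref{riesz} with $\phi^2(\sqrt{2s+\delta}-\sqrt{u+\delta})^+$. This gives
\[
X\le C\sqrt s+C\sqrt s\,(\Lambda X\sqrt s\,W)^{1/2},
\]
first with $u+\delta$ in place of $u$ in the integrands of $X$ and $W$. We absorb $X$ and let $\delta\to0$. Since $\Lambda sW\le\eta$, we get $X\le C\sqrt s$. Consequently
\begin{equation}\label{low}
\int_{3B\cap\{u<2s\}}\en\le Cs,\qquad\int_{3B\cap\{u<2s\}}|F|\le(\Lambda X\sqrt s\,W)^{1/2}\le C\sqrt\eta .
\end{equation}

\noindent\textbf{Step 2.} The high levels are thin on most spheres.

Let $\psi=\min\{(u/s-1)^+,1\}$. Since $|4B\cap\{s<u<2s\}|\le W$, \eqref{low} gives
\[
\int_{3B}|\nabla\psi|\le C\sqrt{W/s}\le C\sqrt\eta\,\eps^{\frac{n-2}{n-1}} .
\]
Let $S_t$ be the sphere of radius $t$ concentric with $B$. Call $t\in(1,3)$ good if $\psi$ vanishes on half of $S_t$ and $\int_{S_t}|\nabla\psi|\le8\int_{3B}|\nabla\psi|$. The other radii have measure at most $1/4$. For good $t$, the Sobolev inequality $\|\psi\|_{(n-1)/(n-2)}\le C\|\nabla\psi\|_1$ on $S_t$ yields
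\begin{equation}\label{slice}
\mathcal H^{n-1}(S_t\cap\{u\ge2s\})\le C\sqrt\eta\,\eps .
\end{equation}
Let $v=(u-2s)^+$. The same inequality applied to $v^2$, together with H\"older's inequality, gives
\[
\int_{S_t}v^2\le C(\sqrt\eta\,\eps)^{\frac2{n-1}}\int_{S_t}|\nabla v|^2=C\eta^{\frac1{n-1}}\Lambda^{-1}\int_{S_t}|\nabla v|^2 .
\]

\noindent\textbf{Step 3.} The high levels carry little flux.

Take a radial cutoff $\phi$ between $2B$ and $3B$, with $|\nabla\phi|\le2$ and $\nabla\phi=0$ off the good spheres. Caccioppoli's inequality gives
\[
\int_{2B\cap\{u>2s\}}\en\le4\Lambda\int v^2|\nabla\phi|^2\le C\eta^{\frac1{n-1}}\int_{3B}\en .
\]
By \eqref{low} and the doubling hypothesis, $\int_{2B}\en\le Cs$ if $\eta$ is small. Now take a cutoff $\phi$ of the same kind between $B$ and $2B$. By \eqref{riesz}, \eqref{low} and \eqref{slice},
\[
1\le\int|F||\nabla\phi|\le C\sqrt\eta+C(\Lambda s\sqrt\eta\,\eps)^{1/2}\le C\eta^{1/4}.
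\]
This is a contradiction for small $\eta$.
\end{proof}

\section{Proof of the lower bound by Carleson packing}\label{sec:pack}

We may assume that $b\le c_0\eps$, with $c_0=c_0(n)$ small. Let $\DD_j$, $j\ge0$, be the family of half-open dyadic cubes of side $2^{-j}$ with $\mu(Q)>0$. Let $Q_j(x)\in\DD_j$ be the cube containing $x$. Write $B_Q$ for the ball concentric with $Q$ of radius $r_Q=\sqrt n\,\ell(Q)$, and put $s_Q=\kappa\mu(Q)r_Q^{2-n}$. Call $Q$ \emph{regular} if $4B_Q\cap\spt f=\emptyset$ and
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu(Q)/\ell(Q)^{n-1}\le\mu(Q^*)/\ell(Q^*)^{n-1}$ for all ancestors $Q^*$ of $Q$;
\item $\omega(10B_Q)\le C_0\mu(Q)$;
\item $\int_{3B_Q}\en\le C_0\int_{2B_Q}\en$;
\item $|4B_Q\cap\{u>s_Q\}|\le|B_Q|/16$.
\end{enumerate}
The \emph{density} of a family $\mathcal F$ is $\limsup_k\frac1k\sum_{j\le k}\sum_{Q\in\mathcal F\cap\DD_j}\mu(Q)$.

\begin{lemma}\label{lem:regular}
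For suitable $C_0$ and $c_0$, the cubes that are not regular have density at most $3/4$.
\end{lemma}

\begin{proof}
(i) Let $\xi_j=\log_2\big(2^n\mu(Q_j(x))/\mu(Q_{j-1}(x))\big)$. Over a maximal run of indices $j\le k$ at which (i) fails, the sum of $\xi_j-1$ is positive. So the number of such indices is at most $\sum_{j\le k}\xi_j^+$. By \eqref{frost}, $\int\sum_{j\le k}\xi_j\,d\mu\le bk+C_*$. Also $\int\xi_j^-d\mu\le\max_{t>0}t\log_2(1/t)<0.54$. Hence (i) fails with density at most $0.54+b$.

(ii) For large $j$, we have $\sum_{Q\in\DD_j}\omega(10B_Q)\le C$, because the $\omega$-measure of small neighborhoods of $E$ tends to $1$. So (ii) fails with density at most $C/C_0$.

(iii) Let $D(x,r)=\int_{B(x,r)}\en$. For small $r$, \eqref{riesz} gives $\omega(B(x,r/2))^2\le C\Lambda r^{n-2}D(x,r)$. Since $\#\DD_j\le C_*2^{nj}$, it follows that
\[
\int\log\frac1{D(x,r)}\,d\mu\le(n+2)\log\frac1r+C_* .
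\]
If (iii) fails for $Q\ni x$, then $D(x,4r_Q)>C_0D(x,r_Q)$. By telescoping, this happens with density at most $C/\log C_0$.

(iv) Let $Q\in\DD_j$ and $4^{-j}\le t\le4^{1-j}$. On $4B_Q$ we have $\mu_t\ge z_0:=c\mu(Q)/|Q|$, and we take $c$ so small that $\kappa tz_0\le s_Q$. The function $z\mapsto zu/(u+\kappa tz)$ is increasing. Hence
\[
\sum_{Q\in\DD_j}\mu(Q)\frac{|4B_Q\cap\{u>s_Q\}|}{|Q|}\le C\,\Theta_\kappa(t).
\]
Since $\kappa\ge1$ and $b\le1/\Lambda$, Proposition \ref{prop:thin} shows that (iv) fails with density at most $C\sqrt b$.
\end{proof}

For regular $Q$ let $g_Q=\sqrt{u/s_Q}\,1_{4B_Q\cap\{u<2s_Q\}}$. Lemma \ref{lem:local} gives $\int g_Q\ge c\eps|Q|$. We claim that $\sum_Qg_Q\le C$.

Suppose that $g_Q(y)$ and $g_{Q'}(y)$ are positive, with $\ell(Q')\le\ell(Q)$. The ancestor of $Q'$ of side $\ell(Q)$ lies in $10B_Q$. By (i) for $Q'$ and (ii) for $Q$,
\[
u(y)<2s_{Q'}\le2C_0\,s_Q\,\ell(Q')/\ell(Q).
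\]
Thus $g_Q(y)\le C(\ell(Q')/\ell(Q))^{1/2}$. In any finite part of the sum, take $Q'$ to be a smallest cube with $g_{Q'}(y)>0$. Each generation contributes a bounded number of terms, so the claim follows.

Therefore the regular cubes satisfy a Carleson condition with respect to \emph{Lebesgue} measure:
\[
\sum_{Q\subset Q^*,\ Q\text{ regular}}|Q|\le C\eps^{-1}|Q^*|\qquad\text{for every dyadic }Q^* .
\]
Let $N_k(x)$ be the number of regular cubes containing $x$ of side at least $2^{-k}$. By the John--Nirenberg inequality, $\int_{Q^*}e^{c\eps N_k}\le C$ for each $Q^*\in\DD_0$. The function $N_k$ is constant on the cubes of $\DD_k$. So Jensen's inequality and \eqref{frost} give
\[
c\eps\int N_k\,d\mu\le C_*+\sum_{Q\in\DD_k}\mu(Q)\log\frac{\mu(Q)}{|Q|}\le bk\log2+C_* .
\]
By Lemma \ref{lem:regular}, $\int N_k\,d\mu\ge k/5$ for large $k$. Hence $b\ge c\eps$. \qed

\section{Optimality}\label{sec:opt}

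Let $\rho$ be a small power of $1/2$, and put
\[
R=M\log(1/\rho),\qquad\Lambda_0=(R/\rho)^2 .
\]
The constant $M=M(n)$ and an integer $N$ will be fixed in Section \ref{sec:iter}. We take $\rho$ so small that $\Lambda_0\le\rho^{-3}$. Until they are fixed, the constants $c,C$ do not depend on $M$ or $N$.

We construct a symmetric matrix $I\le A\le C\Lambda_0I$ and a domain with $\dim\omega_L\ge n-C\rho^{n-1}$. This implies the upper bound in Theorem \ref{thm:sharp}. We use the continuous strong Markov process generated by $\divg(A\nabla)$, whose exit distributions are the elliptic measures \cite{Str}. We call $A$ \emph{tame} on a set if $A\le CI$ there.

\subsection{A tree of wires}

For a dyadic cube $Q\subset Q_0=[0,1]^n$ with center $c_Q$, let $\Gamma_Q$ be the union of the $2^n$ polygonal paths which leave $c_Q$ and move by $\pm\ell(Q)/4$ in the directions $e_1,\dots,e_n$, in this order. They end at the centers of the children of $Q$. To $\Gamma_{Q_0}$ we add a \emph{trunk}, the vertical segment from $c_{Q_0}$ to the top face of $[-1,2]^n$. Each $\Gamma_Q$ lies on lines of the grid of mesh $\ell(Q)/4$ and, apart from the trunk, in the concentric cube $\frac12Q$.

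Let $\Pi_Q$ be the union of the closed dyadic subcubes of $Q$ of side $\rho\ell(Q)$ which meet $\Gamma_Q$. Then $|\Pi_Q|\le C\rho^{n-1}|Q|$. Say that $Q$ \emph{survives} if it lies in no $\Pi_{Q^*}$ with $Q^*\supset Q$, and put
\[
V(Q)=\Big|Q\setminus\bigcup_{Q^*\supseteq Q}\Pi_{Q^*}\Big| .
\]

Let $Q$ survive. Only the ancestors with $\rho\ell(Q^*)=2^{-i}\ell(Q)$, $i\ge1$, reduce $V(Q)$. If $\ell(Q^*)\ge8\ell(Q)$, then $\Gamma_{Q^*}$ meets $Q$ only in the $n$ edges through one vertex. The remaining three cubes $Q^*$ remove at most $C\rho^{n-1}|Q|$. Since $\sum_{i\ge1}(n(2^i-1)+1)2^{-in}\le5/7$, we get $V(Q)\ge(\frac27-C\rho^{n-1})|Q|$. Summing over the children $Q'$ of $Q$,
\[
\sum V(Q')\ge(1-C\rho^{n-1})V(Q)\ge0.28\,|Q| .
\]
Put $m(Q_0)=1$, and divide $m(Q)$ among the children in proportion to $V$. For surviving cubes this gives
\begin{equation}\label{mass}
m(Q)\le C\ell(Q)^{n-C\rho^{n-1}},\qquad c\le\frac{w_{Q'}}{w_Q}\le0.9,\qquad\text{where }w_Q:=m(Q)\ell(Q)^{2-n}.
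\end{equation}

Let $\Gamma$ consist of the trunk and the paths leading to surviving cubes of generation at most $N$. For $Q$ surviving of generation $N$, call $\frac12Q$ a \emph{tip}, and stop the last edge where it meets the tip. For an edge $\gamma\subset\Gamma_Q$, put $\ell_\gamma=\ell(Q)$ and $w_\gamma=w_Q$. Let $m_\gamma\approx m(Q)$ be the total mass of the tips to which $\gamma$ leads.

Edges that are not adjacent are at distance at least $c\rho\max\{\ell_\gamma,\ell_{\gamma'}\}$. When $\rho\le\ell_{\gamma'}/\ell_\gamma\le1$, this follows from the position of the sets $\Gamma_Q$. When the ratio is smaller, it follows from the removal of $\Pi_Q$. Tips are separated from the other edges in the same way.

\subsection{The coefficients}

Replace each edge $\gamma$ by a cylinder $(\RR/m_\gamma\mathbb Z)\times[0,1]$, with coordinates $(z,s)$ and with $s$ increasing away from the root. Where an edge has one successor, glue the circles by the identity. Where it has two, pinch its last circle into two circles of lengths $m_{\gamma'}$ and $m_{\gamma''}$, and glue these by isometries. We obtain a surface $\Sigma$. On $\Sigma\times\{y\in\RR^{n-2}:|y|\le1\}$ we use, over $\gamma$, the metric
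\[
(\rho\ell_\gamma/m_\gamma)^2dz^2+\ell_\gamma^2ds^2+(\rho\ell_\gamma)^2dy^2 .
\]

This space has an embedding $\Phi$ into $\RR^n$ which is locally bi-Lipschitz with constant $C$, and which sends the part over $\gamma$ into the $c\rho\ell_\gamma$-neighborhood of $\gamma$. It is built as follows.

Along an edge, take the product of the edge with a standard solid torus (an annulus if $n=3$) of size $c\rho\ell_\gamma$ in the orthogonal hyperplane. Near a vertex, $\Sigma$ is a cylinder or a flat pair of pants with one cone point, and its circumferences are comparable. It is thus uniformly bi-Lipschitz to a fixed smooth elbow or T-shaped pipe in a three-dimensional subspace, by a map which is linear in $z$ on the boundary circles. Thicken this pipe along a normal frame. Working away from the root, and replacing a pipe by its mirror image when necessary, we arrange that the tori at the two ends of an edge differ by a rotation and a bounded dilation. These are spread along the edge. The initial cross-section lies in the top face of $[-1,2]^n$, and the terminal ones lie in faces of the tips.

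Let $T$ be the interior of the image. We regard $s$ and $y$ as functions on $T$, and call $\{|y|=1\}$ its \emph{side}.

By \eqref{mass}, there is a continuous function $w$ on $\Gamma$, linear on edges, with $w(c_Q)=w_Q$ and $-\partial_sw\approx w_\gamma$. We modify it on the trunk and on the terminal edges. On the trunk it falls from $3$ to $2$ for $0\le s\le\Lambda_0^{-1}$, and then from $2$ to $1$. On the edge leading to the tip $\frac12Q$, it reaches $w_Q$ at $s=1-\Lambda_0^{-1}$, and then falls to $0$. Thus $\sigma:=-\partial_sw/w_\gamma$ is comparable to $\Lambda_0$ on these short end pieces, and to $1$ elsewhere. Set
\[
U=we^{-R|y|},\qquad\mathbf J=C'\Lambda_0\rho^{n-1}\,\Phi_*\big(e^{-R|y|}\,\partial_s\;dz\,ds\,dy\big).
\]
The gluing preserves $dz\,dy$, so $\mathbf J$ is divergence free. With $\beta=w_\gamma e^{-R|y|}/\ell_\gamma$, we have
\[
|\mathbf J|\approx C'\Lambda_0\beta,\qquad-\mathbf J\cdot\nabla U\approx|\mathbf J|\,\sigma\beta,\qquad|\nabla U|^2\le C(\sigma^2+\Lambda_0)\beta^2\le C\sigma\Lambda_0\beta^2 .
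\]
Fix $C'$ so large that $-\mathbf J\cdot\nabla U\ge2|\nabla U|^2$. With $\xi=-\nabla U$, define
\[
A=I+\frac{(\mathbf J-\xi)\otimes(\mathbf J-\xi)}{(\mathbf J-\xi)\cdot\xi}\quad\text{in }T,\qquad A=I\quad\text{elsewhere}.
\]
Then $A\nabla U=-\mathbf J$, so $U$ is a solution in $T$. Moreover $I\le A\le(C\Lambda_0/\sigma)I$. In particular, $A$ is tame on the short end pieces.

\subsection{Traps}

Choose a dyadic number $h\approx\rho$ and a set $H$, the relative interior of a union of dyadic $(n-1)$-cubes of side $h$, which lies between the parts $\{|y|\le0.4\}$ and $\{|y|\le\frac12\}$ of the initial cross-section. The \emph{channel} is the vertical prism of height $h$ above $H$. The \emph{wall} is the closed cube $\widehat Q=[-1-h,2+h]^n$, with $(-1,2)^n$ and the channel removed. The wall, the tips and the matrix $A$ form a \emph{trap}.

Let $\mathbb S$ be the sphere of radius $4\sqrt n$ about $c_{Q_0}$, and let $\U$ be the union of $T$, the channel and $B(c_{Q_0},8\sqrt n)\setminus\widehat Q$.

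\begin{lemma}\label{lem:trap}
There is $C_1=C_1(n)$ such that, if $Ne^{-R/4}\le\rho^{C_1}$, the diffusion started on $\mathbb S$ leaves $\U$
\begin{enumerate}[label=\textup{(\alph*)}]
\item at a tip, with probability at least $p:=\rho^{C_1}$;
\item through the side of $T$, with probability at most $Ne^{-R/4}/p$;
\item at any given tip, with probability at most $e^{R/2}2^{-N(n-C\rho^{n-1})}/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We shall use that
\begin{equation}\label{sum}
\sum_\gamma w_\gamma\ell_\gamma^{n-2}\le C\sum_Qm(Q)\le CN .
\end{equation}

Let $G$ be the Green function of $\U$ with pole on $\mathbb S$. Near the pole $A=I$, and $A\ge I$ everywhere. So Harnack's inequality and a capacity bound give $G\le C$ on the unit sphere about the pole, and hence in $T$. Now $G$ vanishes on $\partial T\setminus H$, and $U\ge e^{-R/2}$ on $H$. Therefore $G\le Ce^{R/2}U$ in $T$.

Let $\phi$ be a cutoff vanishing near the pole. By \eqref{riesz} and Caccioppoli's inequality, the exit probability through $\{\phi=1\}$ is at most
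\[
4\Big(\sup_{\spt\phi}G\Big)\int_{\U}A\nabla\phi\cdot\nabla\phi .
\]
For the side over $\gamma$, take $\phi$ supported in $\{|y|\ge3/4\}$ over $\gamma$ and its neighbors. The bound is then $\rho^{-C}e^{-R/4}w_\gamma\ell_\gamma^{n-2}$, and \eqref{sum} gives (b). Taking $\phi$ supported over a terminal edge and using \eqref{mass} gives (c).

For (a), let $\chi=\chi(y)$ be a cutoff between $\{|y|\le\frac14\}$ and $\{|y|\le\frac13\}$. Let $g$ be the solution in $\U$ with boundary values $\chi$ on the terminal cross-sections and $0$ elsewhere. It suffices to bound $g$ from below on $\mathbb S$. By Caccioppoli's inequality, the energy of $g$ over $\gamma$ is at most $\rho^{-C}\ell_\gamma^{n-2}$.

Let $\zeta$ increase linearly from $0$ to $1$ on the part $0\le s\le\Lambda_0^{-1}/2$ of the trunk, and let it equal $1$ on the rest of $T$. Test the equation of $g$ with $\zeta\chi U\in W_0^{1,2}(T)$. Since $\divg\mathbf J=0$ and $\mathbf J\cdot\nabla\chi=0$, we obtain
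\[
\int_{\text{tips}}\chi^2|\mathbf J\cdot\nu|\,d\mathcal H^{n-1}=\int\chi g\,\mathbf J\cdot\nabla\zeta+\int U\chi A\nabla\zeta\cdot\nabla g+\int U\zeta A\nabla\chi\cdot\nabla g ,
\]
where $\nu$ is the unit normal. The left side is at least $\rho^C$, because the masses of the tips add up to $1$. By \eqref{sum}, the last term is at most $\rho^{-C}Ne^{-R/4}$. By Caccioppoli's inequality, the other two are at most $\rho^{-C}$ times the supremum of $g$ over the $c\Lambda_0^{-1}$-neighborhood of $\spt(\chi\nabla\zeta)$.

Hence $g\ge\rho^C$ at some point of that neighborhood. This point is joined to $\mathbb S$, through the channel, by a Harnack chain of $C\log(1/\rho)$ balls on whose doubles $A$ is tame. So $g\ge\rho^C$ on $\mathbb S$.
\end{proof}

\subsection{Iteration}\label{sec:iter}

Fix a dyadic cube which, after an integer translation of the trap, contains $B(c_{Q_0},16\sqrt n)$. By rescaling, we can install a trap in any dyadic cube. Let $S$ be a finite union of closed dyadic cubes on which $A=I$. To \emph{refine $S$ at scale $d$} is to cut it into dyadic \emph{cells} of side $d$, install a trap in each cell, and replace $S$ by the union of the new walls and tips.

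Let $N_1=\lceil\rho^{-C_1-1}\rceil$ and $N=\lceil\rho^{-C_1-n-2}\rceil$. Fix $M$ so large that $Ne^{-R/4}\le\rho^np^2$. Let $\theta=\rho^{M'}$, where $M'=M'(n)$ is a large integer, and put
\[
\lambda=\theta^{N_1+1}2^{-N},\qquad r_k=\lambda^k .
\]
Start with $S_0=[0,1]^n$ and $A=I$. Given $S_k$, refine it at scale $\theta r_k$. Then refine the new walls at scale $\theta^2r_k$, and continue in this way, for $N_1$ \emph{levels} in all. The resulting set $S_{k+1}\subset S_k$ consists of the tips of all these levels and the walls of the last one. It is a union of dyadic cubes of side $r_{k+1}$.

Let $S_\infty=\bigcap_kS_k$. In the limit we obtain a symmetric matrix $I\le A\le C\Lambda_0I$ on $\RR^n\setminus S_\infty$, and we put $A=I$ on $S_\infty$.

To each set $S$ that is refined we attach a length $D$. It is $r_k$ if $S=S_k$, and $\rho^4d'$ if $S$ is a wall installed at scale $d'$. In both cases $S$ is a union of cubes of side $D$, the matrix $A$ is tame in the $D$-neighborhood of $S$ outside $S$, and the scale $d$ of the refinement satisfies $d/D\le\theta\rho^{-4}$.

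\begin{lemma}\label{lem:escape}
Let $Z$ be the whole set obtained after finitely many refinements, including that of $S$. If $\dist(x,S)\le d$, the diffusion started at $x$ leaves $B(x,D/2)$ before hitting $Z$ with probability at most $\eta:=C(\theta\rho^{-4})^c$.
\end{lemma}

\begin{proof}
We argue by downward induction on the refinements, with $\theta$ so small that $\eta\le1/2$. By the induction hypothesis, from any point of a wall installed in $S$, the diffusion hits $Z$ within distance $d$ with probability at least $1/2$. This is trivial if the wall lies in $Z$.

Suppose that the diffusion is on $\partial B(x,r)$, where $Cd\le r\le D/C$. Since $A$ is tame outside $S$, it hits $S$ inside $B(x,Cr)$ with probability at least $c$. From a point of $S$ it reaches either $Z$ or the boundary of its cell. From there it hits the wall of that cell within distance $Cd$ with probability at least $c$, by a Harnack chain in the tame region. So it hits $Z$ before leaving $B(x,2Cr)$ with probability at least $c$. Now apply the strong Markov property on $c\log(D/d)$ successive spheres.
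\end{proof}

Fix $M'$ so that $N_1\eta\le\rho^n$. Start the diffusion at a point near $S_0$ and outside it. Let $\tau_k$ be the hitting time of $S_k$, let $Y_k$ be the hitting point, and let $\mathcal F_k$ be the past at time $\tau_k$. Let $Y_\infty=\lim Y_k$.

\noindent\textbf{Step 1.} One stage.

From time $\tau_k$ we perform \emph{trials}, beginning at level $1$. A trial at level $i$ starts when the diffusion meets the sphere $\mathbb S$ of a trap of that level. It ends when the diffusion leaves the corresponding set $\U$. An exit at a tip is a success, and an exit through the side is a failure. After an exit through the outer sphere we stay at level $i$. After an exit at the wall we pass to level $i+1$, or fail if $i=N_1$. We also fail if, while we wait for a trial, the diffusion hits $S_{k+1}$ or no further trial occurs.

Each level begins at a point $x$ on the boundary of a refined set $S$, and $S_{k+1}\cap B(x,D/2)$ lies in the traps installed in $S$. So by Lemma \ref{lem:escape}, the last kind of failure has probability at most $\eta$ at each level. By Lemma \ref{lem:trap}(a), the expected number of trials is at most $1/p$. The event $\mathcal G_k$ of success therefore satisfies, on $\{\tau_k<\infty\}$,
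\[
\PP(\mathcal G_k^c\mid\mathcal F_k)\le N_1\eta+(1-p)^{N_1}+Ne^{-R/4}p^{-2}\le3\rho^n .
\]
A ball $B$ of radius $5r_{k+1}$ meets at most one tip of each trap of this stage. Both $(N_1+1)\log(1/\theta)$ and $\log(e^{R/2}p^{-2})$ are at most $\rho^nN$. Hence Lemma \ref{lem:trap}(c) gives
\begin{equation}\label{spread}
\PP(\mathcal G_k,\ Y_{k+1}\in B\mid\mathcal F_k)\le\lambda^{n-C\rho^{n-1}} .
\end{equation}

\noindent\textbf{Step 2.} Backtracking is rare.

Let $t_k$ be the number of $j\in\{0,\dots,k\}$ such that the path leaves $B(Y_k,r_j)$ between the times $\tau_k$ and $\tau_{k+1}$. Set $t_k=0$ if $\tau_k=\infty$. Apply Lemma \ref{lem:escape} to $S_k,S_{k-1},\dots$ in turn, with $Z=S_{k+1}$. This gives $\PP(t_k\ge t\mid\mathcal F_k)\le\eta^t$.

By the law of large numbers for martingales and the Borel--Cantelli lemma, almost surely on $\{Y_\infty\text{ exists}\}$,
\[
\limsup_k\frac1k\sum_{i\le k}\big(t_i+1_{\mathcal G_i^c}\big)\le C\rho^n,\qquad t_k=o(k).
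\]
If $t_i\le(i-j)/2$ for all $i\ge j$, then $|Y_\infty-Y_j|\le\sum_{i\ge j}r_{i-t_i}\le2r_j$. Each $i$ violates this condition for at most $2t_i$ values of $j$. For large $k$, no $i>2k$ violates it for any $j\le k$. Consequently, for all $k$ beyond a random $k_0$, at least $(1-C\rho^n)k$ indices $i<k$ satisfy both $\mathcal G_i$ and $|Y_{i+1}-Y_\infty|\le2r_{i+1}$.

\noindent\textbf{Step 3.} Conclusion.

Fix $x\in\RR^n$ and $k\ge k_1$. If $k_0\le k_1$ and $Y_\infty\in B(x,r_k)$, then $Y_{i+1}\in B(x,5r_{i+1})$ for each of these indices. Summing over the possible sets of indices and using \eqref{spread},
\[
\PP\big(k_0\le k_1,\ Y_\infty\in B(x,r_k)\big)\le2^k\lambda^{(n-C\rho^{n-1})(1-C\rho^n)k}\le r_k^{\,n-C\rho^{n-1}} ,
\]
with a larger $C$ in the last term. So the law of $Y_\infty$ charges no set of dimension less than $n-C\rho^{n-1}$.

Let $\Omega$ be the component of $B(0,10\sqrt n)\setminus S_\infty$ containing the starting point. By Lemma \ref{lem:escape}, its elliptic measure gives positive mass to $S_\infty$, and on $S_\infty$ it is dominated by the law of $Y_\infty$. Hence $\dim\omega_L\ge n-C\rho^{n-1}$.

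For large $\Lambda$, choose $\rho\approx\Lambda^{-1/2}\log\Lambda$ so that $C\Lambda_0\le\Lambda$. For bounded $\Lambda$, the upper bound follows from $b(n,\Lambda)\le1$. This completes the proof of Theorem \ref{thm:sharp}. \qed

\begin{thebibliography}{HMMTZ}

\bibitem[ABG]{ABG} M. Albert, M. Badger and A. Genschaw, \emph{One-ring Bourgain alternative and a 5-decimal bound on the dimension of harmonic measure}, arXiv:2610.28037.

\bibitem[As]{As} K. Astala, \emph{Area distortion of quasiconformal mappings}, Acta Math. 173 (1994).

\bibitem[BG]{BG} M. Badger and A. Genschaw, \emph{Lower bounds on Bourgain's constant for harmonic measure}, arXiv:2205.15101.

\bibitem[BGL]{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem[BS]{BS} P. Bella and M. Sch\"affner, \emph{Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations}, Comm. Pure Appl. Math. 74 (2021).

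\bibitem[Bi]{Bi} C. J. Bishop, \emph{Some questions concerning harmonic measure}, IMA Vol. Math. Appl. 42, Springer, 1992.

\bibitem[Bo]{Bo} J. Bourgain, \emph{On the Hausdorff dimension of harmonic measure in higher dimension}, Invent. Math. 87 (1987).

\bibitem[CFK]{CFK} L. Caffarelli, E. Fabes and C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. 30 (1981).

\bibitem[DM]{DM} G. David and S. Mayboroda, \emph{Good elliptic operators on Cantor sets}, Adv. Math. 383 (2021).

\bibitem[GW]{GW} M. Gr\"uter and K.-O. Widman, \emph{The Green function for uniformly elliptic equations}, Manuscripta Math. 37 (1982).

\bibitem[GM]{GM} I. Guill\'en-Mola, \emph{On the packing-dimension analogue of Bourgain's constant}, arXiv:2611.16945.

\bibitem[HMMTZ]{HMMTZ} S. Hofmann, J. M. Martell, S. Mayboroda, T. Toro and Z. Zhao, \emph{Uniform rectifiability and elliptic operators satisfying a Carleson measure condition}, arXiv:2008.04834.

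\bibitem[JW]{JW} P. Jones and T. Wolff, \emph{Hausdorff dimension of harmonic measures in the plane}, Acta Math. 161 (1988).

\bibitem[KP]{KP} C. Kenig and J. Pipher, \emph{The Dirichlet problem for elliptic equations with drift terms}, Publ. Mat. 45 (2001).

\bibitem[KR]{KR} P. Koskela and S. Rohde, \emph{Hausdorff dimension and mean porosity}, Math. Ann. 309 (1997).

\bibitem[MM]{MM} L. Modica and S. Mortola, \emph{Construction of a singular elliptic-harmonic measure}, Manuscripta Math. 33 (1980).

\bibitem[OV]{OV} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. 173 (2000).

\bibitem[St]{St} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier 15 (1965).

\bibitem[Str]{Str} D. Stroock, \emph{Diffusion semigroups corresponding to uniformly elliptic divergence form operators}, S\'eminaire de Probabilit\'es XXII, Springer, 1988.

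\bibitem[Sw]{Sw} C. Sweezy, \emph{The Hausdorff dimension of elliptic measure: a counterexample to the Oksendahl conjecture in $\RR^2$}, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[W]{W} T. Wolff, \emph{Counterexamples with harmonic gradients in $\RR^3$}, Essays on Fourier Analysis in Honor of Elias M. Stein, Princeton Univ. Press, 1995.

\bibitem[X1]{X1} \emph{A dimension-independent gap for harmonic measure}, arXiv:2612.11001.

\bibitem[X2]{X2} \emph{Universal dimension drop for harmonic measure}, arXiv:2612.15393.

\end{thebibliography}

\end{document}
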